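\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\e{\mathbf{e}}
\def\W{\mathcal{W}}
\def\CC{\mathcal{C}}
\def\ep{\varepsilon}
\def\om{\omega}
\def\pa{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Counterexamples of class $C^{1,1}$ to the convex Seifert conjecture on brake orbits and to Anosov's conjecture on closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $\Sigma\subset\R^{2n}$ be a compact convex hypersurface which is invariant under $(q,p)\mapsto(q,-p)$. The convex Seifert conjecture predicts at least $n$ brake orbits on $\Sigma$. We first show that two equilibria of a Hamiltonian rotation can be fused into one without creating any periodic orbit. The new Hamiltonian is of class $C^{1,1}$, so its flow is still unique. We then insert it into Katok's construction. For every $n\ge11$ this gives a uniformly convex reversible $C^{1,1}$ hypersurface in $\R^{2n}$ with exactly eleven brake orbits. For every odd $n\ge9$ it gives a $C^{1,1}$ Finsler metric on $S^n$ with exactly $n$ prime closed geodesics, one fewer than in Katok's examples and in Anosov's conjecture. The two conjectures in class $C^2$ are not decided here.}
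\end{abstract}

\section{Introduction}

Let $\Sigma$ be the boundary of a compact convex neighbourhood of the origin in $\R^{2n}=\C^n$. Suppose that $\Sigma$ is \emph{reversible}, that is, invariant under complex conjugation $N$. This paper applies Katok's deformation to the brake orbit problem on $\Sigma$. The new ingredient is a way of fusing two closed orbits of a Katok flow. It is compatible with a quotient by $\Z_2$. Katok's deformation of the round metric also appears in \cite{Liu}, where H.~Liu carried it over to finite quotients of spheres, and used it both to prove a lower bound for the number of closed geodesics and to show that the bound is attained.

Write $\Sigma=H^{-1}(1)$, where $H$ is positively homogeneous of degree two. We call $\Sigma$ \emph{uniformly convex of class $C^{1,1}$} if $\nabla H$ is Lipschitz and $H-c|x|^2$ is convex for some $c>0$. Then
\[
\dot x=\sqrt{-1}\,\nabla H(x)
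\]
defines a flow on $\Sigma$. A \emph{brake orbit} is a periodic orbit which, after a time shift, satisfies $x(-t)=Nx(t)$. Equivalently, it is a periodic orbit which meets $\R^n$. Orbits are counted by their images. An ellipsoid with pairwise incommensurable frequencies has exactly $n$ brake orbits.

In 1948, Seifert \cite{Sei} found a brake orbit in every analytic mechanical system whose potential well is a disc, and suggested that there should be $n$ of them. A proof for mechanical systems was announced by Giamb\`o, Giannoni and Piccione \cite{GGP}. It does not cover general convex or star-shaped hypersurfaces. For these, Rabinowitz \cite{Rab} obtained one brake orbit in 1987, and Szulkin \cite{Szu} obtained $n$ in 1989 under a $\sqrt2$-pinching condition. On convex $C^2$ hypersurfaces which are also centrally symmetric, Long, Zhang and Zhu \cite{LZZ} found two brake orbits, and C.~Liu and Zhang \cite{LZ2} found $n$. The convex case $n=2$ was settled by Frauenfelder and Kang \cite{FK}. The assertion that $n$ brake orbits exist without central symmetry is the \emph{convex Seifert conjecture}. We refer to \cite{LZ1}, \cite{KKK} and the recent paper of P.~Liu and Xie \cite{LX} for this conjecture, its star-shaped version and its present state.

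There is a parallel problem for closed geodesics. In 1973, Katok \cite{Kat} constructed Finsler metrics on $S^n$ with only $2[\frac{n+1}{2}]$ prime closed geodesics, and Anosov \cite{Ano} conjectured that this number is the minimum. This was proved for $n=2$ by Bangert and Long \cite{BL}, and for bumpy metrics under curvature conditions in \cite{Wan}, \cite{DLW} and \cite{Liu}. Recent bounds under other hypotheses are in \cite{DD} and \cite{LQ}. Ziller \cite{Zil} observed that near the round metric Lusternik--Schnirelmann theory gives only $n$ short closed geodesics, and that on $S^3$ there may be just three short ones. Such examples leave the long closed geodesics uncontrolled.

Both problems make sense as soon as the Hamiltonian is $C^1$, and the flow is unique when it is $C^{1,1}$. For the related problem of closed characteristics, \c{C}ineli, Ginzburg and G\"urel \cite{CGG} point out that the known methods need $C^2$ data, and suggest that the multiplicity bound might fail in class $C^1$ in high dimensions. As far as we know, no convex reversible hypersurface with fewer than $n$ brake orbits, and no Finsler sphere with fewer closed geodesics than Katok's, was known even in class $C^1$. We construct both in class $C^{1,1}$. They come from the following fusion theorem.

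\begin{theorem}\label{T1}
Let $l\ge4$. There is a rotation field $V$ on $S^{2l}$, vanishing only at the two poles, with the following property. Let $f_0(\zeta,\eta)=\eta(V(\zeta))$ be its Hamiltonian on $T^*S^{2l}$. Then there exist a meridian $K$ in the zero section with midpoint $o$, a symplectomorphism $\Phi:T^*S^{2l}\setminus K\to T^*S^{2l}\setminus\{o\}$ and a $C^{1,1}$ function $f$ such that

{\rm (i)} $f=f_0$ and $\Phi={\rm id}$ outside an arbitrarily small neighbourhood of the zero section;

{\rm (ii)} $o$ is the only critical point of $f$, and $f$ is $C^2$ away from $o$;

{\rm (iii)} the non-constant periodic orbits of $f$ are exactly the $\Phi$-images of those of $f_0$.
\end{theorem}

Our main result shows that in class $C^{1,1}$ no lower bound for the number of brake orbits can grow with the dimension.

\begin{theorem}\label{T2}
For every $n\ge11$ there is a uniformly convex reversible hypersurface of class $C^{1,1}$ in $\R^{2n}$ which carries exactly eleven brake orbits. It can be chosen arbitrarily $C^{1,1}$-close to an ellipsoid whose semi-axes take the values $1$ and $\sqrt2$.
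\end{theorem}

We say that a Finsler metric $F$ is of class $C^{1,1}$ if $F^2$ has a locally Lipschitz differential and is uniformly convex on the fibres. Its geodesics are the projections of the orbits of a locally Lipschitz Hamiltonian vector field. The two orientations of a curve are counted separately.

\begin{theorem}\label{T3}
For every odd $n\ge9$ there is a Finsler metric of class $C^{1,1}$ on $S^n$ with exactly $n$ prime closed geodesics. On nonzero vectors it is $C^2$, except along the velocity rays of one closed geodesic. It can be chosen arbitrarily $C^{1,1}$-close to the round metric, and it descends to a metric on $\R P^n$ with exactly $n$ prime closed geodesics.
\end{theorem}

\begin{remark}
These theorems disprove both conjectures in every class from $C^1$ to $C^{1,1}$. The conjectures are usually stated for $C^2$ or smooth data, and we do not settle them in that form. What follows for that form is that a proof must use more than uniqueness of the flow and bounds on second derivatives. The Hamiltonians in Theorem \ref{T2} are not claimed to be mechanical.
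\end{remark}

\begin{remark}
The metrics of Theorem \ref{T3} have the form $F^*(\xi)=|\xi|(1+\ep h)$, where $h$ is a function on the space of oriented great circles. This space is a closed symplectic manifold of dimension $2n-2$, so $h$ has at least $n$ critical points, and each gives a closed geodesic. Hence the number $n$ is optimal for metrics of this form.
\end{remark}

Several ideas are borrowed. Stopping an irrational flow at a point goes back to Stepanoff, see \cite{Oxt}. The use of divergent conjugacies is in the spirit of Anosov and Katok \cite{AK}, and the small divisor argument is R\"ussmann's \cite{Rus}. Critical points of functions were fused by Takens \cite{Tak}. The closest precedent is the work of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}, who collapsed an invariant tree to obtain a Hamiltonian homeomorphism with one fixed point. Here we must keep two derivatives bounded, in order to preserve convexity, and we must control orbits of all periods.

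Section 2 fixes the rotation and proves the small divisor estimate. In Section 3 we join the poles by an arc of equilibria. In Section 4 we collapse this arc and prove Theorem \ref{T1}. Section 5 inserts the result into Katok's deformation, and Section 6 contains the proofs of Theorems \ref{T2} and \ref{T3}.

Hamiltonian vector fields are defined by $i_{X_f}(d\eta\wedge d\zeta)=-df$. Smooth means $C^\infty$, and $C$ denotes positive constants which may change from line to line.

\section{Rotations of spheres and small divisors}

Let $\T=\R^4/2\pi\Z^4$ and $\om=(\om_1,\dots,\om_4)=(1,2^{1/4},2^{1/2},2^{3/4})$. For $l\ge4$, let $\T$ act on $\C^l$ by
\begin{equation}\label{act}
\theta\cdot v=(e^{i\theta_1}v_1,\dots,e^{i\theta_4}v_4,\;e^{2i\theta_1}v_5,\dots,e^{(l-3)i\theta_1}v_l).
\end{equation}
Let $V$ generate the flow $v\mapsto(t\om)\cdot v$. Its frequencies are $\om_1,\dots,\om_4$ and $\om_j=j-3$ for $5\le j\le l$. They are distinct positive algebraic numbers. Put
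\[
Z=\{(v_0,v)\in\R\times\C^l\mid v_0^2+|v|^2=1\},\qquad \e=l^{-1/2}(1,\dots,1),
\]
and identify $Z$ with the zero section of $T^*Z$. The only critical points of $f_0=\eta(V)$ are the poles $(\pm1,0)$. Let $K$ be the closed half great circle which joins them through $o=(0,\e)$.

Let $\iota$ be the cotangent lift of $(v_0,v)\mapsto(-v_0,v)$. Let $N$ be the cotangent lift of $(v_0,v)\mapsto(v_0,\bar v)$ followed by $\eta\mapsto-\eta$. Then $\iota$ is symplectic, $N$ is anti-symplectic, and both preserve $f_0$ and $K$.

Away from the poles we write $(v_0,v)=(\tanh s,\sigma/\cosh s)$ with $s\in\R$ and $\sigma\in S^{2l-1}$. The \emph{polar charts} are the stereographic coordinates $u=e^{\mp s}\sigma$ at the poles $(\pm1,0)$.

The point $\e$ has trivial stabilizer. So near $\T\e$ we can write $\sigma=\theta\cdot\exp_{\e}(y)$, where $y$ is a small vector normal to $\T\e$ in $S^{2l-1}$. In the coordinates $\zeta=(s,y,\theta)$ we have $V=\om\cdot\pa_\theta$, and conjugation is $(s,y,\theta)\mapsto(s,\bar y,-\theta)$.

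\begin{lemma}\label{div}
Let $0<\delta\le\frac12$. Let $g(y,\theta)$ be smooth with zero mean in $\theta$, and suppose that its Fourier coefficients satisfy
\[
|\pa_y^\gamma\hat g(y,k)|\le A\delta^{4-|\gamma|}(1+\delta|k|)^{-8},\qquad|\gamma|\le3.
\]
Then the solution $\psi$ of $\om\cdot\pa_\theta\psi=g$ with zero mean is smooth, and
\[
|\pa^\alpha_{y,\theta}\psi|\le CA\,\delta^{1-|\alpha|}\log(1/\delta),\qquad|\alpha|\le3.
\]
\end{lemma}

\begin{proof}
For $k\in\Z^4\setminus\{0\}$, the number $k\cdot\om$ is a nonzero algebraic integer in a field of degree four, and its conjugates are $O(|k|)$. Its norm is at least one in absolute value, so $|k\cdot\om|\ge C^{-1}|k|^{-3}$. Thus $\hat\psi=\hat g/(ik\cdot\om)$ defines a smooth function.

For $X\ge2$, the $O(X^4)$ numbers $k\cdot\om$ with $|k|\le X$ include $0$ and have mutual distances at least $C^{-1}X^{-3}$. Comparison with the harmonic series gives
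\[
\sum_{0<|k|\le X}|k\cdot\om|^{-1}\le CX^3\log X.
\]
Split the Fourier series of $\pa^\alpha\psi$ at $|k|=2^m/\delta$, $m\ge0$. The $m$-th part is at most
\[
CA\,\delta^{4-|\alpha|}\,2^{-5m}\,(2^m/\delta)^3\log(2^m/\delta).
\]
Summing over $m$ proves the lemma.
\end{proof}

The next definition records how fast our Hamiltonian will vanish on $K$.

\begin{definition}
Let $K'\subset K$ be a compact arc which avoids the poles. Let $(s,\nu)$ be smooth coordinates on $T^*Z$ near $K'$ in which $K=\{\nu=0\}$. A function $g$ is \emph{small along $K'$} if, near $K'$,
\begin{equation}\label{small}
|\pa_s^m\pa_\nu^\alpha g|\le C|\nu|^{9/4-|\alpha|},\qquad m+|\alpha|\le2.
\end{equation}
\end{definition}

If a smooth local diffeomorphism $(s,\nu)\mapsto(\tilde s,\tilde\nu)$ preserves $K$, then $\tilde\nu$, $\pa_s\tilde\nu$ and $\pa_s^2\tilde\nu$ are $O(|\nu|)$. By the chain rule, (\ref{small}) is preserved by such maps, uniformly in compact families. In particular it does not depend on the coordinates.

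\section{An arc of equilibria joining the poles}

In this section we stop the flow of $f_0$ along $K$. On every nonzero energy level the motion will remain linear in suitable angles.

\begin{proposition}\label{arc}
For every neighbourhood $\W$ of $\T K$ in $T^*Z$ there are a compact $\T$-invariant set $\CC$ with $K\subset\CC\subset\W$ and a $C^{1,1}$ function $f_1$ on $T^*Z$, invariant under $\iota$ and $N$, such that

{\rm (i)} $f_1=f_0$ outside $\CC$, and $f_1$ is $C^2$ away from the poles;

{\rm (ii)} over $\{|u|\le e^{-1}\}$ in each polar chart, $f_1$ is positively homogeneous of degree two in $u$ and its conjugate momentum jointly;

{\rm (iii)} $f_1$ is small along every compact subarc of $K$ which avoids the poles;

{\rm (iv)} the critical set of $f_1$ is $K$, and neither $f_0$ nor $f_1$ has a non-constant periodic orbit in $\CC$.
\end{proposition}

By (i), the complement of $\CC$ is invariant under both flows, and therefore so is $\CC$.

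\begin{proof}
We use the coordinates $\zeta=(s,y,\theta)$. Split the momentum linearly as $\eta=(\eta_0,\eta')$. Here $\eta_0=f_0$, and $\eta'$ consists of the momenta of $s$ and $y$ and the projection to $\om^\perp$ of the momentum of $\theta$. The gradient $\pa_\zeta$ splits accordingly as $(\om\cdot\pa_\theta,D')$. We split a second momentum variable in the same way as $P=(E,J)$.

\medskip
{\bf Step 1.} {\it The generating function.}

Fix smooth functions as follows.
\begin{itemize}
\item $b:\R\to[0,1]$ is supported in $(-1,1)$ and equals $1$ on $[-\frac23,\frac23]$.
\item $k:\R\to\R$ is odd and supported in $(-1,1)$. It satisfies $k(t)=t$ for $|t|\le\frac1{256}$, and $tk(t)\ge0$, $k'(t)\ge-\frac1{64}$ for all $t$.
\item $\beta:\T\to\R$ is even, has mean $1$, and vanishes for $|\theta|\le1$.
\item $a:\R\to(0,1]$ is even, and $a(s)=e^{-2|s|}$ for $|s|\ge1$.
\end{itemize}
Let $j_0$ be a large integer. For $j\ge j_0$ put $r_j=2^{-j}$ and $c_j=32^{j-j_0}\le r_j^{-5}$, and define
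\[
g_j(y,\theta)=c_j\,b\Big(\frac{|(y,\theta)|}{r_j^4}\Big),\qquad
\kappa_j(s,P)=ar_j^9\,k\Big(\frac{E}{ar_j^9}\Big)\,b\Big(\frac{|J|}{ar_j}\Big).
\]
Let $B_j=\{|E|\le ar_j^9,\ |J|\le ar_j\}$. Then
\begin{equation}\label{nest}
\kappa_j=0\ \text{ outside }B_j,\qquad\kappa_j=E\ \text{ on a neighbourhood of }B_{j+1}.
\end{equation}
Let $\bar g_j(y)$ be the mean of $g_j$ in $\theta$, and let $\psi_j$ be the solution with zero mean of
\[
\om\cdot\pa_\theta\psi_j=g_j-\bar g_j\beta.
\]
It is odd in $\theta$, radial in $y$, and vanishes for $|y|\ge r_j^4$. Lemma \ref{div} applies with $\delta=r_j^4$ and $A=Cc_j$. Hence, for $|\alpha|\le3$,
\begin{equation}\label{psi}
|\pa^\alpha\psi_j|\le Cjc_jr_j^{4-4|\alpha|},\qquad|\pa^\alpha\bar g_j|\le Cr_j^{11-4|\alpha|}.
\end{equation}
Set $S(\zeta,P)=\sum_j\psi_j\kappa_j$. This sum is locally finite for $P\ne0$. We shall solve $\eta=P+\pa_\zeta S$ for $P$, that is,
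\begin{align}
\eta'&=J+D'S,\label{eqJ}\\
\eta_0&=E+\sum_j(g_j-\bar g_j\beta)\kappa_j,\label{eqE}
\end{align}
and define $f_1(\zeta,\eta)=E$.

For $|s|\ge1$ these equations are unchanged if $|s|$ is increased by $t$ and all momenta are multiplied by $e^{-2t}$. In a polar chart this is the dilation of position and momentum by $e^{-t}$. Thus (ii) will be automatic, and it suffices to work on $|s|\le2$. The constants in Steps 1 and 2 do not depend on $j$ or $j_0$.

\medskip
{\bf Step 2.} {\it Solution of the equations.}

By a \emph{$j$-derivative} we mean a product of at most two of the operators
\[
\pa_s,\quad r_j^4\pa_y,\quad r_j^4\pa_\theta,\quad r_j^9\pa_E,\quad r_j\pa_J,
\]
including the empty product. When $\eta'$ is the independent variable, $r_j\pa_J$ is replaced by $r_j\pa_{\eta'}$.

By (\ref{psi}), all $j$-derivatives of $D'(\psi_j\kappa_j)$ are $O(jr_j^4)$. So $D'S$ is continuous, and it is Lipschitz in $J$ with constant $C\sum_jjr_j^3$. This is less than $\frac12$ when $j_0$ is large. Hence (\ref{eqJ}) has a unique solution $J(\zeta,E,\eta')$. It is continuous, it is smooth where $P\ne0$, and it equals $\eta'$ when $E=0$. Put
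\[
\hat\kappa_j(\zeta,E,\eta')=\kappa_j(s,E,J(\zeta,E,\eta')).
\]

{\bf Claim.} {\it For large $j_0$, each $\hat\kappa_j$ is smooth, its $j$-derivatives are $O(r_j^9)$, and $\pa_E\hat\kappa_j\ge-\frac1{62}$.}

By (\ref{nest}), this is clear at points with $P\notin B_j$ or $P\in B_{j+1}$. Near any other point,
\[
S=E\sum_{m<j}\psi_m+\psi_j\kappa_j.
\]
Since $|E|\le r_j^9$ at the point and $\sum_{m<j}mc_m\le jc_j$, all $j$-derivatives of $D'S$ are $O(jr_j^4)$ there. Divide (\ref{eqJ}) by $r_j$ and differentiate implicitly. We find that
\begin{equation}\label{Jclose}
\text{all $j$-derivatives of }(J-\eta')/r_j\text{ are }O(jr_j^3)\qquad\text{when }P\in B_j\setminus B_{j+1}.
\end{equation}
The chain rule gives the bound on the $j$-derivatives of $\hat\kappa_j$. It also gives $\pa_E\hat\kappa_j=\pa_E\kappa_j+O(jr_j^3)$. As $\pa_E\kappa_j\ge-\frac1{64}$, the Claim follows.

Equation (\ref{eqE}) now reads
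\[
\eta_0=\Theta(\zeta,E,\eta'):=E+\sum_jg_j\hat\kappa_j-\beta\sum_j\bar g_j\hat\kappa_j.
\]
The $j$-derivatives of $\bar g_j\hat\kappa_j$ are $O(r_j^{20})$, so its ordinary $C^2$ norm is $O(r_j^2)$. The second series therefore converges in $C^2$, and its norm is small when $j_0$ is large. The terms of the first series are $O(r_j^4)$ and are supported in the nested closed sets
\[
Q_j=\{|(y,\theta)|\le r_j^4,\ P\in B_j\}.
\]
Thus $\Theta$ is continuous, and it is $C^2$ outside $Q_\infty=\bigcap_jQ_j=\{y=0,\ \theta=0,\ P=0\}$.

Outside $Q_{j_0}$ we have $\pa_E\Theta\ge\frac12$. Near a point of $Q_j\setminus Q_{j+1}$ the function $\beta$ vanishes, and
\begin{equation}\label{loc}
\Theta=A_jE+g_j\hat\kappa_j,\qquad A_j=1+\sum_{m<j}c_m\in\Big[\frac{c_j}{31},\,c_j\Big].
\end{equation}
So $\pa_E\Theta\ge c_j/62$ there, by the Claim. Moreover $\Theta=E$ when $E=0$ and when $|E|$ is large. Hence $E\mapsto\Theta$ is an increasing homeomorphism of $\R$, and $f_1$ is well defined and continuous.

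In the variables $(\zeta,\eta)$ the set $Q_\infty$ is $K$ without the poles. Outside it, $f_1$ is $C^2$ and $\pa f_1/\pa\eta_0>0$. Also $\{f_1=0\}=\{f_0=0\}$, and $f_1$ is smooth off this level.

Let $\CC$ be the union of the two poles and the set $\{|y|\le r_{j_0}^4,\ \eta\in B_{j_0}\}$. In a polar chart the momenta in $\CC$ are $O(r_{j_0}|u|)$. So $\CC$ is compact and $\T$-invariant, and it lies in $\W$ for large $j_0$. Outside $\CC$ the solution is $P=\eta$, and we extend $f_1$ by $f_0$ to all of $T^*Z$. Since $S\circ\iota=S$ and $S\circ N=-S$, the function $f_1$ is invariant under $\iota$ and $N$. From now on $j_0$ is fixed.

\medskip
{\bf Step 3.} {\it Regularity along $K$.}

Let $\nu=(y,\theta,\eta)$ be small and nonzero. The corresponding point lies in $Q_j\setminus Q_{j+1}$ for some $j$. Write $r=r_j$, and note that $c_jr^9$ is a fixed multiple of $r^4$. Divide (\ref{loc}) by $c_jr^9$ and use the variables
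\[
s,\quad(y,\theta)/r^4,\quad\eta'/r,\quad\eta_0/(c_jr^9),\quad E/r^9.
\]
The resulting equation has uniformly bounded derivatives up to order two, and its derivative in the last variable is at least $\frac1{62}$. Implicit differentiation gives
\begin{equation}\label{est}
|\pa_s^m\pa_\nu^\alpha f_1|\le Cr^{9-4|\alpha|},\qquad m+|\alpha|\le2.
\end{equation}

Next, $r^4\le C|\nu|$. Indeed, since the point is not in $Q_{j+1}$, one of three cases occurs.
\begin{itemize}
\item $|(y,\theta)|>r_{j+1}^4$. Then there is nothing to prove.
\item $|J|>ar_{j+1}$. Then $|\eta'|\ge r/C$ by (\ref{Jclose}).
\item $|E|>ar_{j+1}^9$. Then $|\eta_0|\ge A_j|E|\ge r^4/C$, because $E\hat\kappa_j\ge0$.
\end{itemize}
So (\ref{est}) implies (\ref{small}), which proves (iii). In particular $f_1$ is $C^2$ across $K$ away from the poles, and $df_1=0$ there. By homogeneity, $f_1$ has bounded second derivatives near the poles and is critical at them. This proves (i), the $C^{1,1}$ regularity, and the assertion about the critical set.

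\medskip
{\bf Step 4.} {\it Absence of periodic orbits.}

On $\CC$ without the poles, the flow of $f_0$ satisfies $\dot\theta=\om$, so it has no periodic orbit. On the common zero level, $X_{f_1}$ is a nonnegative multiple of $X_{f_0}$. So this level contains no non-constant periodic orbit of $f_1$ in $\CC$.

Where $f_1\ne0$, the variables $(\zeta,P)$ are smooth coordinates, and
\[
\eta\,d\zeta=P\,d(\zeta+\pa_PS)+d(S-P\cdot\pa_PS).
\]
Thus $(\zeta+\pa_PS,P)$ are local canonical coordinates, in which the Hamiltonian is $E$. The $\T$-component of $\zeta+\pa_PS$ is therefore a well-defined map to $\T$ which moves with constant velocity $\om$ along every orbit. No such orbit is periodic. This proves (iv).
\end{proof}

\section{Collapse of the arc and proof of Theorem \ref{T1}}

In this section we compare two Liouville vector fields. One of them repels from $K$ and the other from $o$.

\begin{proposition}\label{col}
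Let $\W$ and $f_1$ be as in Proposition \ref{arc}. There are a smooth closed ball $U\subset\W$ containing $K$ in its interior and a symplectomorphism $\Phi:T^*Z\setminus K\to T^*Z\setminus\{o\}$ with the following properties. The map $\Phi$ is the identity outside $U$ and near $\pa U$, and it commutes with $\iota$ and $N$. The function $f=f_1\circ\Phi^{-1}$, extended by $f(o)=0$, is $C^{1,1}$, and $df(o)=0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} {\it Coordinates near $K$.}

Choose an even smooth function $\rho$, positive on $(-1,1)$, an odd diffeomorphism $s_0:(-1,1)\to\R$, and an odd smooth function $\mu$. We require $\rho=1-x$, $s_0=-\log(1-x)$ and $\mu=1$ for $x\ge\frac12$. For $|x|<1$ and small $q$ in the real orthogonal complement of $\e$, put
\[
u=\rho(x)\e+q,\qquad\sigma=u/|u|,\qquad s=s_0(x)-\mu(x)\log\big(|u|/\rho(x)\big).
\]
For $|x|\ge\frac12$ this is the point with polar coordinate $u=(1-|x|)\e+q$, so the map extends past $x=\pm1$. It is injective on $[-1,1]\times\{0\}$ and has invertible differential there. Hence $(x,q)$ are coordinates on $Z$ near $K=[-1,1]\times\{0\}$.

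Let $p$ and $\xi$ be the conjugate momenta, and write $z=(q,\xi)$. Then $o$ is the origin, and
\[
\iota(x,p,q,\xi)=(-x,-p,q,\xi),\qquad N(x,p,q,\xi)=(x,-p,\bar q,-\bar\xi).
\]

{\bf Step 2.} {\it Construction of $\Phi$.}

Choose an odd smooth function $w$ with $w'<1$ and $w<0$ on $(0,1)$, such that $w=-x/16$ for $|x|\le\frac13$ and $w=(x-1)/2$ for $x\ge\frac23$. Consider the Liouville fields
\[
L_0=\tfrac12(x\pa_x+p\pa_p+z\pa_z),\qquad L_1=w(x)\pa_x+(1-w'(x))p\pa_p+\tfrac12z\pa_z.
\]
Their Liouville forms satisfy $\lambda_1=\lambda_0+dG$, where $G=p(x/2-w(x))$.

Let $\phi$ be smooth and even, with $\phi=0$ on $[-1,1]$ and $x\phi'(x)>0$ elsewhere. Put $\varrho=\phi(x)+p^2+|z|^2$. Then $K=\{\varrho=0\}$, and both $L_0\varrho$ and $L_1\varrho$ are positive off $K$. Let $U=\{\varrho\le3\delta\}$ with $\delta$ small. It is a star-shaped ball.

Take a smooth function $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,\delta]$ and $1$ on $[2\delta,\infty)$. Let $L$ be the Liouville field of $\lambda=\lambda_0+d(\chi(\varrho)G)$. Since $X_\varrho$ preserves $\varrho$,
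\[
L\varrho=(1-\chi(\varrho))L_0\varrho+\chi(\varrho)L_1\varrho>0\qquad\text{on }U\setminus K.
\]
Also $L=L_0$ near $K$, and $L=L_1$ near $\pa U$. Let $\varphi_\tau$ and $\varphi'_\tau$ be the flows of $-L_1$ and $-L$. They identify $[0,\infty)\times\pa U$ with $U\setminus K$ and with $U\setminus\{o\}$ respectively. In both cases the Liouville form becomes $e^{-\tau}\lambda_1|_{\pa U}$. Therefore
\[
\Phi(\varphi_\tau(X))=\varphi'_\tau(X),\qquad X\in\pa U,\ \tau\ge0,
\]
defines a symplectomorphism. It is the identity near $\pa U$, and we extend it by the identity. It commutes with $\iota$ and $N$, because these preserve $U$, $L_1$ and $L$.

\medskip
{\bf Step 3.} {\it The functions $F_\tau=e^\tau f_1\circ\varphi_\tau$, $\tau\ge0$, are uniformly bounded in $C^2(U\setminus K)$.}

Fix $\tau$ and a point of $U\setminus K$. Let $\tau_1$ and $\tau_2$ be the first times at which its $\varphi$-orbit satisfies $|x|\ge\frac14$ and $|x|\ge\frac34$. Replace either time by $\tau$ if it exceeds $\tau$ or does not exist. Then $0\le\tau_2-\tau_1\le T$, where $T$ depends only on $w$.

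On $U\cap\{|x|>\frac23\}$ the field $L_1$ is half the radial field of a polar chart, and $|u|<e^{-1}$ if $\delta$ is small. So $L_1f_1=f_1$ there, by Proposition \ref{arc}(ii). This region is forward invariant under $\varphi$. Thus near the chosen point
\[
F_\tau=F_{\tau_2}=e^{\tau_1}F_{\tau_2-\tau_1}\circ\varphi_{\tau_1}.
\]
The functions $F_t$ with $0\le t\le T$ are uniformly bounded in $C^2(U\setminus K)$. This settles the case $\tau_1=0$.

By Proposition \ref{arc}(iii), these functions also satisfy (\ref{small}) uniformly on $U\cap\{|x|\le\frac13\}$, with $x$ in place of $s$ and with $\nu=(p,z)$. If $\tau_1>0$, then near the chosen point
\[
\varphi_{\tau_1}(x,p,z)=(e^{\tau_1/16}x,\ e^{-17\tau_1/16}p,\ e^{-\tau_1/2}z).
\]
Hence for $m+|\alpha|\le2$,
\[
|\pa_x^m\pa_\nu^\alpha F_\tau|\le Ce^{\tau_1}\,e^{m\tau_1/16}\,e^{-|\alpha|\tau_1/2}\,e^{-(9/4-|\alpha|)\tau_1/2}=Ce^{(m-2)\tau_1/16}\le C.
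\]

{\bf Step 4.} {\it Regularity of $f$.}

Fix a small compact spherical shell centred at $o$ and contained in $\{\varrho<\delta\}$. For $X$ in this shell we have $\varphi'_\tau(X)=e^{-\tau/2}X$, and so
\[
e^\tau f(e^{-\tau/2}X)=F_\tau(\Phi^{-1}(X)).
\]
The map $\Phi^{-1}$ is smooth on the shell. Step 3 therefore gives $|\pa^\alpha f(X)|\le C|X|^{2-|\alpha|}$ for $|\alpha|\le2$ and all small $X\ne0$. Thus $f$ is $C^{1,1}$ and $df(o)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{arc}, $f_1$ has critical set $K$, is $C^2$ off $K$, and has the same non-constant periodic orbits as $f_0$. The map $\Phi$ conjugates the flow of $f_1$ off $K$ to the flow of $f$ off $o$. So the theorem follows from Proposition \ref{col}.
\end{proof}

\section{Katok's deformation on spheres and ellipsoids}

In this section we consider two closed contact manifolds $(Y,\alpha)$. Each has a $2\pi$-periodic Reeb flow $R^t$ with generator $R$, an action of $\T$ preserving $\alpha$, and an invariant Legendrian copy of $Z$.

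\medskip
{\bf Case A.} Let $l\ge4$, and let $Y$ be the unit cotangent bundle of the round sphere $S^{2l+1}\subset\R\times\R\times\C^l$. The torus acts through (\ref{act}), and $Z$ is the fibre over $(1,0,0)$.

\medskip
{\bf Case B.} Let $l=5$, and let $Y=H_0^{-1}(1)\subset\C\times\C^5\times\C^5$ with the standard contact form, where
\[
H_0(z,w)=\tfrac12|z|^2+|w|^2,\qquad w=(w^+,w^-).
\]
Then $R^t(z,w)=(e^{it}z,e^{2it}w)$. An element $\theta\in\T$ acts by $(z,\theta\cdot w^+,(-\theta)\cdot w^-)$. We embed $Z$ by
\[
(v_0,v)\mapsto(\sqrt2\,v_0,\ v/\sqrt2,\ \bar v/\sqrt2).
\]
On $Z$, the map $R^\pi$ restricts to $\iota$ and complex conjugation restricts to $N$.

\medskip
For an $R^t$-invariant $C^{1,1}$ function $g$ on $Y$, define $X_g$ by $\alpha(X_g)=g$ and $i_{X_g}d\alpha=-dg$. Katok's deformation by $g$ is the vector field $R+\ep X_g$, with $\ep>0$ small. Its orbits are the radial projections of the characteristics of the hypersurface $\{\lambda(1+\ep g)=1\}$ in the symplectization $((0,\infty)\times Y,d(\lambda\alpha))$. The classical choice is $h_0=\alpha(V)$, for which $X_{h_0}=V$; see \cite{Kat}, \cite{Zil} and \cite[Section 4]{Liu}.

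\begin{lemma}\label{lin}
Let $\ep$ be transcendental. Then $R+\ep V$ has exactly $2l+2$ closed orbits in Case A. In Case B its closed orbits are the eleven coordinate circles. In both cases they are Reeb orbits on which $dh_0=0$.
\end{lemma}

\begin{proof}
In Case A, embed $Y$ in $\C^{2l+2}$ by $(q,p)\mapsto q-ip$. The flow becomes linear, with frequencies $1\pm\ep\om_j$ and the double frequency $1$. In Case B it is linear with frequencies $1$ and $2\pm\ep\om_j$. Since the $\om_j$ are algebraic, the ratio of two different frequencies is irrational. So every closed orbit lies in one eigenspace.

Each simple eigenspace meets $Y$ in one circle. The double eigenspace in Case A meets $Y$ in two circles, namely the two orientations of the great circle in $\R\times\R\times\{0\}$. On all these circles $V$ is a multiple of $R$, and hence $dh_0=0$.
\end{proof}

We call the closed orbits through the poles of $Z$ \emph{polar}. In Case A there are two polar orbits. In Case B both poles lie on the $z$-circle, so there is one.

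\begin{lemma}\label{tube}
There are an invariant open neighbourhood $\W$ of $\T K$ in $T^*Z$ and an embedding $\jmath:\W\to Y$, equal to the inclusion on $Z\cap\W$, with $\jmath^*d\alpha=d\eta\wedge d\zeta$ and $h_0\circ\jmath=f_0$. The map $(t,X)\mapsto R^t\jmath(X)$ is an open embedding of
\[
(\R/2\pi\Z)\times\W\ \text{ in Case A},\qquad
\big((\R/2\pi\Z)\times\W\big)\big/\big((t,X)\sim(t+\pi,\iota X)\big)\ \text{ in Case B}.
\]
In Case B, $\jmath$ intertwines $N$ with complex conjugation.
\end{lemma}

\begin{proof}
Let $\Gamma=\T$ in Case A. In Case B let $\Gamma$ be the compact group generated by $\T$, $R^\pi$ and conjugation. Using a $\Gamma$-invariant metric, exponentiate the orthogonal complement of $TZ$ in $\ker\alpha$. This gives an invariant hypersurface transverse to $R$, on which $d\alpha$ is symplectic and in which $Z$ is Lagrangian.

By Weinstein's neighbourhood theorem \cite{Wei}, a neighbourhood of $Z$ in this hypersurface is symplectomorphic to a neighbourhood of the zero section in $T^*Z$, by a map which is the identity on $Z$. With invariant choices in Moser's argument, this map is equivariant under $\Gamma$, including its anti-symplectic elements. This defines $\jmath$. The functions $h_0\circ\jmath$ and $f_0$ generate the same flow and vanish on $Z$, so they agree.

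The map $(t,X)\mapsto R^t\jmath(X)$ is a local diffeomorphism. It suffices to check injectivity over the compact set $\T K$ and then shrink $\W$. In Case A, injectivity holds because a geodesic returns to its initial point only at times in $2\pi\Z$.

In Case B, suppose that $R^t$ maps $(v_0,v)\in\T K$ into $\T K$. We must show that $t\in\pi\Z$. If $v_0\ne0$, then $e^{it}$ is real, as required. If $v_0=0$, the relation $w^-=\overline{w^+}$ forces $e^{2it}=\pm1$. The value $-1$ would give $\theta\cdot\e=-\e$ for some $\theta$. By (\ref{act}) this means $e^{i\theta_1}=e^{2i\theta_1}=-1$, which is impossible.
\end{proof}

We call the image of this open embedding the \emph{tube}. Apply Propositions \ref{arc} and \ref{col} to $\W$. Define $h(R^t\jmath(X))=f(X)$ on the tube, and $h=h_0$ elsewhere. Since $f$ is $\iota$-invariant, $h$ is well defined. It is $C^{1,1}$ and $R^t$-invariant, and it is $C^2$ away from the Reeb orbit through $o$. In Case B it is also invariant under conjugation.

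\begin{proposition}\label{count}
Let $\ep$ be transcendental. The closed orbits of $R+\ep X_h$ are the non-polar orbits of Lemma \ref{lin} and the Reeb orbit through $o$.
\end{proposition}

\begin{proof}
For $A\subset\W$, write $\tilde A$ for the union of the Reeb orbits through $\jmath(A)$. Define $h_1$ from $f_1$ in the same way as $h$ from $f$. The fields $R+\ep X_{h_1}$ and $R+\ep V$ agree outside the compact invariant set $\tilde\CC$.

On the tube, $\alpha=dt+\jmath^*\alpha$, and these fields project to $\ep X_{f_1}$ and $\ep X_{f_0}$. A closed orbit in $\tilde\CC$, traversed twice if necessary, projects to a periodic orbit in $\CC$. By Proposition \ref{arc}(iv), this projection is an equilibrium. Hence the closed orbits of $R+\ep X_{h_1}$ outside $\tilde K$ are exactly the non-polar orbits. These miss the whole tube, because $dh_0$ vanishes on them and $f_0$ is critical only at the poles.

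The form $\Phi^*\jmath^*\alpha-\jmath^*\alpha$ is closed on the simply connected set $U\setminus K\cong U\setminus\{o\}$, and it vanishes near the sphere $\pa U$. So it equals $dB$ for a unique function $B$ which vanishes near $\pa U$. By uniqueness, $B\circ\iota=B$. The map
\[
(t,X)\mapsto(t-B(X),\Phi(X))
\]
thus extends by the identity to a diffeomorphism $Y\setminus\tilde K\to Y\setminus\widetilde{\{o\}}$ which preserves $\alpha$. It carries $h_1$ to $h$ and fixes the non-polar orbits. Finally, $h$ and $dh$ vanish on the Reeb orbit through $o$, so $R+\ep X_h=R$ there.
\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T2}]
We use Case B.

\medskip
{\bf Step 1.} {\it A hypersurface in $\C^{11}$ whose closed orbits all lie in a complex hyperplane.}

Let $F$ be the extension of $h$ to $\C\times\C^{10}$ which is positively homogeneous of degree two. Its gradient is globally Lipschitz, and
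\[
F(\bar z,\bar w)=F(z,w),\qquad F(-z,w)=F(z,w).
\]
The second identity is invariance under $R^\pi$. Let $\ep>0$ be small and transcendental. By Proposition \ref{count}, the level $\{H_0+\ep F=1\}$ has exactly eleven closed orbits. They are the ten $w$-coordinate circles and the circle
\[
t\mapsto e^{2it}(0,\e/\sqrt2,\e/\sqrt2).
\]
All of them lie in $\{z=0\}$, and each contains a real point.

\medskip
{\bf Step 2.} {\it An $O(r)$-invariant extension, where $r=n-10$.}

Put $D(\zeta,w)=F(\zeta,w)-F(0,w)$ for $\zeta\in\C$. Since $F$ is even in $\zeta$, both $D$ and $\nabla D$ vanish at $\zeta=0$. As $\nabla D$ is Lipschitz,
\begin{equation}\label{D}
|D|\le C|\zeta|^2,\qquad|\nabla D|\le C|\zeta|.
\end{equation}
For $z\in\C^r$ let $\zeta(z)=(z_1^2+\dots+z_r^2)^{1/2}$, which is defined up to sign. Choose a smooth function $\chi$ which vanishes on $[0,\frac12]$ and equals $1$ near $1$. Define
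\[
\tilde F(z,w)=F(0,w)+\chi\big(|\zeta(z)|/|z|\big)\,D(\zeta(z),w),
\]
where the last term is $0$ at $z=0$. Since $D$ is even in $\zeta$, this is well defined. It is homogeneous of degree two, it is invariant under conjugation and under the real group $O(r)$, and it equals $F$ on $\{z_2=\dots=z_r=0\}$.

Near the support of the cut-off, the local branches of $\zeta(z)$ are smooth and homogeneous of degree one. The cut-off is smooth and homogeneous of degree zero. By (\ref{D}), the gradient of the last term is therefore $O(|z|)$, and it is locally Lipschitz on $\{z\ne0\}$ with a uniform constant. It follows that $\nabla\tilde F$ is globally Lipschitz.

Let
\[
H(z,w)=\tfrac12|z|^2+|w|^2+\ep\tilde F(z,w),\qquad\Sigma=H^{-1}(1)\subset\C^r\times\C^{10}.
\]
For small $\ep$, the hypersurface $\Sigma$ is reversible and uniformly convex of class $C^{1,1}$. As $\ep\to0$, it converges in $C^{1,1}$ to an ellipsoid with semi-axes $\sqrt2$ and $1$.

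\medskip
{\bf Step 3.} {\it $\Sigma$ has exactly eleven brake orbits.}

The flow of $H$ is unique, so it commutes with $O(r)$. It therefore preserves the fixed space $\{z_2=\dots=z_r=0\}$ of $O(r-1)$. On this symplectic subspace it is the flow of Step 1. This gives eleven brake orbits on $\Sigma$.

Conversely, a brake orbit contains a point $(z,w)$ with $z\in\R^r$. Some element of $O(r)$ moves $z$ to the first coordinate axis. It then moves the whole orbit to one of the eleven closed orbits of Step 1. These lie in $\{z=0\}$, which $O(r)$ fixes pointwise. So the given orbit is itself one of the eleven.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Write $n=2l+1$ with $l\ge4$, and use Case A. For small transcendental $\ep>0$ put
\[
F^*(\xi)=|\xi|\big(1+\ep h(\xi/|\xi|)\big),\qquad H=\tfrac12(F^*)^2.
\]
On bounded sets, $H-\frac12|\xi|^2$ has $C^{1,1}$ norm $O(\ep)$. By homogeneity, $H$ is uniformly convex on the fibres. Its fibre derivative is locally bi-Lipschitz and is Lipschitz-close to that of the round metric.

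Let $\frac12F^2$ be the Legendre transform of $H$. Its fibre derivative is the inverse of that of $H$. Its base derivative is minus that of $H$ at the corresponding point. So $F$ is a Finsler metric of class $C^{1,1}$, and it tends to the round metric in $C^{1,1}$ as $\ep\to0$. It is $C^2$ at the vectors corresponding to points where $H$ is $C^2$.

The prime closed geodesics of $F$ correspond to the closed orbits of $R+\ep X_h$. By Lemma \ref{lin} and Proposition \ref{count}, their number is
\[
(2l+2)-2+1=n.
\]
The antipodal map acts on $Y$ as $R^\pi$. It preserves $h$, and it preserves each of these $n$ orbits, since they are Reeb orbits. Hence $F$ descends to $\R P^n$ and has exactly $n$ prime closed geodesics there.
\end{proof}

\end{document}
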